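\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{{\it Remark}}

\newcommand{\nc}{\newcommand}
\nc{\C}{{\mathbb C}}
\nc{\R}{{\mathbb R}}
\nc{\Z}{{\mathbb Z}}
\nc{\K}{{\mathbb K}}
\nc{\dd}{{\rm d}}
\nc{\ddc}{{\rm dd}^c}
\nc{\ee}{{\rm e}}
\nc{\ii}{{\bf i}}
\nc{\tr}{{\rm tr}}
\nc{\ce}{{\mathscr E}}
\nc{\cm}{{\mathscr M}}
\nc{\co}{{\mathscr O}}
\nc{\cv}{{\mathscr V}}
\nc{\av}[1]{\left\langle #1\right\rangle}
\nc{\pf}{\noindent{\it Proof.} }
\nc{\done}{$\Diamond$\medskip}

\begin{document}

\title{On the energy spectrum and the classification of\\
Yang--Mills instantons over the Riemannian Kerr space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify all finite energy ${\rm SU}(2)$ Yang--Mills instantons over the
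Riemannian Kerr space, assuming nothing about their decay, holonomy or
symmetry. The irreducible ones correspond to stable pairs consisting of an
algebraic bundle on $\C\times\C P^1$ and a non-Archimedean norm on its rational
sections, and their energy is given by an explicit series.

This determines the energy spectrum. If $2\pi\theta$ is the rotation angle of
the space at infinity, then the non-zero energies are exactly the real numbers
larger than $\inf_{q\geq 1}q\,{\rm dist}(q\theta ,\Z )$. So there is an energy
gap if and only if $\theta$ is badly approximable. Moreover, for irrational
$\theta$ every non-empty moduli space of positive energy contains a Hilbert cube.
\end{abstract}
\centerline{AMS Classification: Primary: 53C07; Secondary: 14J60, 58D27, 81T13}
\centerline{Keywords: {\it Kerr gravitational instanton; Yang--Mills instanton;
energy; stable bundle}}


\section{Introduction}\label{one}

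The {\it Riemannian Kerr spaces} are complete Ricci-flat metrics of cubic volume
growth on $\R^2\times S^2$. Up to scale they depend on one number
$\theta\in [0,1)$, and $\theta =0$ is the Schwarzschild space. At infinity such
a space looks like the quotient of $\R^4$ by a screw motion of angle
$2\pi\theta$.

Two basic questions about Yang--Mills instantons over spaces of this
asymptotically locally flat (ALF) kind are which energies occur and whether the
moduli spaces are finite dimensional. Etesi and Jardim \cite{ete-jar} and Etesi
\cite{ete} studied them for ``admissible'' instantons, which decay rapidly and
satisfy a holonomy condition; the integrality of the energy in this class is the
subject of \cite{ete}. Over the multi-Taub--NUT spaces and $\R^3\times S^1$,
finite energy alone forces quadratic curvature decay and Abelian asymptotics, by
work of Cherkis, Larra\'\i n-Hubach and Stern \cite{che-lar-ste, che-ste}.
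Outside the hyper-K\"ahler setting less is available. Over the Schwarzschild
space Nagy and Oliveira \cite{nag-oli} classified the spherically symmetric
${\rm SU}(2)$ instantons, which include the earlier solutions of
\cite{cha-duf, ete-hau, mos-tav}. In all these examples the end is fibered by
circles of bounded length. For irrational $\theta$ the Kerr space has no such
fibration, and we know of no earlier classification of its instantons or
determination of their energies. Here we answer both questions for every Kerr
space and for all ${\rm SU}(2)$ instantons of finite energy.

In Sect. \ref{two} we identify the Kerr space with $\C\times\C P^1$, using its
known conformally K\"ahler structure \cite{apo-cal-gau, biq-gau}. The monomial
$u^iz^j$ grows at infinity with exponent $i+\theta j$. This leads to the notion
of a stable pair $(E,\nu )$, where $E$ is an algebraic bundle and $\nu$
prescribes the growth exponents of its rational sections.

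In Sect. \ref{three} we prove an inequality for Hermitian metrics over the
Riemann sphere. It takes the place of a curvature decay estimate; quadratic
decay turns out to be false in general. In Sect. \ref{four} it is used to attach
a pair to every instanton. In Sect. \ref{five} we prove the converse and obtain
the classification: {\it irreducible finite energy ${\rm SU}(2)$ instantons
correspond bijectively to the stable pairs for which the series
{\rm (\ref{energy})} converges, and the sum of this series is the energy}
(Theorem \ref{classification}).

The two questions are settled in Sect. \ref{six}. Put
\begin{equation}
\mu (\theta ):=\inf_{q=1,2,\dots}q\,{\rm dist}(q\theta ,\Z ).
\label{mu}
\end{equation}
Then {\it the set of energies of ${\rm SU}(2)$ instantons over the Kerr space is
$\{ 0\}\cup (\mu (\theta ),+\infty )$} (Theorem \ref{spectrum}). Furthermore
{\it if $\theta$ is irrational then the moduli space of each energy larger than
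$\mu (\theta )$ contains an infinite dimensional torus}, so it is not even a
countable union of finite dimensional manifolds (Theorem \ref{cube}). Sect.
\ref{seven} contains some closing comments.

Several ideas are borrowed. Recovering an algebraic structure and a filtration
from the growth of sections goes back to Cornalba--Griffiths \cite{cor-gri} and
Simpson \cite{sim}. When infinity is a divisor the resulting objects are
parabolic bundles, as in Biquard's correspondence \cite{biq}, and for rational
$\theta$ our pairs are objects of that kind. The functional, the heat flow, the
Dirichlet problem and the limiting homomorphism used below are due to Donaldson
\cite{don1, don2}. Slopes of his functional were expressed in non-Archimedean
terms, in a different setting, by Hashimoto and Keller \cite{has-kel}. Spaces of
norms were introduced by Goldman and Iwahori \cite{gol-iwa}. The new feature of
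irrational $\theta$ is that there are norms with no orthogonal basis, analogous
to Berkovich's points of type 4 \cite{ber}, and that many of them give
instantons of finite energy.


\section{An overview of the Kerr geometry and of stable pairs}\label{two}

Fix $m>0$ and $a\geq 0$. Put $b=\sqrt{m^2+a^2}$, $r_\pm =m\pm b$,
$\kappa =b/(2mr_+)$ and
\[\theta :=a/b\in [0,1).\]
With $\Delta =(r-r_+)(r-r_-)$ and $\Sigma =r^2-a^2\cos^2\vartheta$ the Kerr
metric on $M=\R^2\times S^2$ is
\[g=\Sigma\Big(\frac{\dd r^2}{\Delta}+\dd\vartheta^2\Big)
+\frac{\Delta}{\Sigma}(\dd\tau +a\sin^2\vartheta\,\dd\phi )^2
+\frac{\sin^2\vartheta}{\Sigma}\big( (r^2-a^2)\dd\phi -a\,\dd\tau\big)^2.\]
Here $(\sqrt{r-r_+},\kappa\tau )$ are polar coordinates on $\R^2$ and
$(\vartheta ,\phi -\theta\kappa\tau )$ are spherical coordinates on $S^2$. Set
\[u=\frac{(r-r_+)^{1/2}}{(r-r_-)^{r_-/2r_+}}\,
\ee^{\kappa (r-a\cos\vartheta +\ii\tau )},\qquad
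\zeta =\Big(\frac{r-r_-}{r-r_+}\Big)^{\theta /2}\tan\frac{\vartheta}{2}\,
\ee^{-\ii\phi},\qquad z=u^\theta\zeta .\]
The functions $u$ and $z$ are single valued, while $\zeta$ is defined up to a
constant phase. We write $t=\log\vert u\vert$ and $M_T=\{ t\leq T\}$. We denote
by $\pi :M\to\C$ the map given by $u$, and by $P_u$ its fibers.

\begin{lemma}
The map $(u,z)$ identifies $M$ with $\C\times\C P^1$, and the metric
$g/(4\pi (r-a\cos\vartheta )^2)$ is K\"ahler. On $t\geq 1$ it is uniformly
equivalent to
\begin{equation}
\frac{\vert\dd\log u\vert^2}{t^2}+
\frac{\vert\dd\zeta\vert^2}{(1+\vert\zeta\vert^2)^2}.
\label{model}
\end{equation}
Its K\"ahler form $\omega$ satisfies
\[\int_{P_u}\omega =1,\qquad
c:=\int_{z=\infty}\omega =\frac{1-\theta +\sqrt{1-\theta^2}}{2},\qquad
\int_M\omega^2=\theta +2c=1+\sqrt{1-\theta^2}.\]
\label{kerr}
\end{lemma}

\pf For fixed $\vartheta$ the function $\vert u\vert^2$ increases from $0$ to
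$+\infty$ with positive $r$-derivative. Along a level set of $u$ the function
$\log\vert z\vert$ increases from $-\infty$ to $+\infty$ with positive
$\vartheta$-derivative. Also $u$ and $z$ are smooth positive multiples of the
standard complex coordinates of $\R^2$ and $S^2$. So $(u,z)$ is a
diffeomorphism. With $w=\kappa^{-1}\log u$, differentiation gives
\begin{align*}
\alpha &:=\dd w-a\sin^2\vartheta\,\dd\log\zeta
=\Sigma\,\dd r/\Delta +\ii (\dd\tau +a\sin^2\vartheta\,\dd\phi ),\\
\beta &:=a\,\dd w+(r^2-a^2)\,\dd\log\zeta
=\Sigma\,\dd\vartheta /\sin\vartheta -\ii ((r^2-a^2)\dd\phi -a\,\dd\tau ).
\end{align*}
Thus $g=(\Delta\vert\alpha\vert^2+\sin^2\vartheta\,\vert\beta\vert^2)/\Sigma$ is
Hermitian, and
\[4\pi\omega =-\dd\Big(\frac{1}{r-a\cos\vartheta}\Big)\wedge
(\dd\tau +a\,\dd\phi )
+\dd\Big(\frac{r\cos\vartheta}{r-a\cos\vartheta}\Big)\wedge\dd\phi\]
is closed. As $r\to +\infty$ we have $t/r\to\kappa$ and
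$\vert\zeta\vert /\tan (\vartheta /2)\to 1$. The coframes
$(\alpha /r,\,\sin\vartheta\,\beta /r^2)$ and
$(\dd w/r,\,\sin\vartheta\,\dd\log\zeta )$ differ by a matrix $1+O(1/r)$, which
gives (\ref{model}). The three integrals are elementary and equal $1$,
$(r_+-a)/2b$ and $r_+/b$. \done

By an {\it instanton} we mean a smooth anti-self-dual ${\rm SU}(2)$-connection
$\nabla_A$ on $M$, for the complex orientation, with finite energy
\[\ce (A)=\frac{1}{8\pi^2}\Vert F_A\Vert^2_{L^2(M)}=\int_Mc_2(A).\]
The isometry $\vartheta\mapsto\pi -\vartheta$ reverses the orientation, so the
self-dual theory is the same. An instanton is {\it irreducible} if it has no
parallel line subbundle. By conformal invariance we may and shall work with
$\omega$. An instanton is then the Chern connection of a
{\it Hermitian--Yang--Mills} (HYM) metric $h$ on a rank $2$ holomorphic bundle
$E$: the form $\Theta =\frac{\ii}{2\pi}F_h$ satisfies $\Theta\wedge\omega =0$.
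Throughout, $\det E$ is trivialized, isomorphisms respect the trivializations,
and metrics on $E$ have determinant $1$.

We shall use two standard theorems.
\begin{itemize}
\item[(i)] {\it The Dirichlet problem} \cite[Theorem 1]{don2}. On a holomorphic
bundle over a compact connected K\"ahler manifold with non-empty boundary, every
smooth Hermitian metric given over the boundary extends to a unique HYM metric.
The condition $\det h=1$ is preserved, because $\log\det h$ is harmonic.

\item[(ii)] {\it Uhlenbeck's compactness and removable singularity theorems}
\cite[Sect. 4.4]{don-kro}. Consider anti-self-dual connections on domains
exhausting $M$, such that the upper limits of their energies on compact sets
have a common bound. Then a subsequence converges modulo gauge, smoothly on
compact sets away from finitely many points, to an instanton. If no energy is
lost then there are no exceptional points.
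\end{itemize}

Next we set up some potential theory. Let
$\ddc =\frac{\ii}{\pi}\partial\overline{\partial}$, so that $f$ is subharmonic
when $\ddc f\wedge\omega\geq 0$. Let $\av{f}_t$ be the mean of
$\int_{P_u}f\omega$ over the circle $\vert u\vert =\ee^t$. Since
$\ddc\pi_*(f\omega )=\pi_*(\ddc f\wedge\omega )$, we have
\begin{equation}
\frac{\dd}{\dd t}\av{f}_t=\int_{M_t}\ddc f\wedge\omega ,
\label{jensen}
\end{equation}
and $\av{f}_t$ is convex on any interval over which $f$ is subharmonic. We write
\[f\approx\lambda t\qquad\mbox{if}\qquad\av{\vert f-\lambda t\vert}_t=o(t)
\quad\mbox{as }t\to +\infty .\]
Fix a smooth radial function $\psi (u)\geq 0$ with $\ddc\psi >0$ on $\C$, such
that $\psi +\log t$ is an affine function of $t$ for $t\geq 1$. By (\ref{model}),
$\ddc\psi\wedge\omega\geq\omega^2/C$. Hence if $s$ is a holomorphic section of a
Hermitian holomorphic bundle with bounded mean curvature, then for a constant
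$C$ depending only on the bound
\begin{equation}
\log\vert s\vert +C\psi\mbox{ is subharmonic, and so is }
\log\vert s\vert -C\log t\mbox{ on }t\geq 1.
\label{sub}
\end{equation}

Let $\co (N)$ be the line bundle of the divisor $N\cdot\{ z=\infty\}$. We give
it the metric $\vert 1\vert^2=(1+\vert z\vert^2\ee^{-2\theta\chi})^{-N}$, where
$\chi (u)$ is smooth and equals $t$ for $t\geq 0$. The Chern form $\eta$ of
$\co (1)$ is bounded. For $t\geq 1$ it restricts on $P_u$ to the round form
$\sigma_u$ of area $1$ in the coordinate $\zeta$, which is uniformly comparable
with $\omega\vert_{P_u}$. We have $\eta =[z=\infty ]-\ddc\log\vert 1\vert$. Here
$\av{\log\vert 1\vert}_t$ is bounded, $\pi_*(\eta\log\vert 1\vert )$ is constant,
and $\eta$ restricts to $-\theta\,\ddc\chi$ on $z=\infty$. Therefore
\begin{equation}
\int_M\eta\wedge\omega =c,\qquad\pi_*\eta^2=-\theta\,\ddc\chi .
\label{eta}
\end{equation}

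We turn to the algebraic objects. Let $\K =\C (u,z)$. For a polynomial $f$ let
$\deg f$ be the largest value of $i+\theta j$ among the monomials $u^iz^j$
occurring in $f$. On the level $t$, the function $\ee^{-t\deg f}f$ is a
polynomial of fixed degree in $u/\vert u\vert$ and $z/\vert u\vert^\theta$. For
$f\neq 0$ its coefficient vector stays in a compact set not containing $0$. So
\begin{equation}
\log\vert f\vert\approx (\deg f)\,t.
\label{degree}
\end{equation}
In particular $\deg$ is additive on products. It extends to $\K$, with
$\deg 0=-\infty$, and (\ref{degree}) holds for all non-zero $f\in\K$.

\begin{definition}
A {\em pair} $(E,\nu )$ consists of an algebraic rank $2$ bundle $E$ on
$M=\C\times\C P^1$ with trivialized determinant, and a function $\nu$ on its
space $E_\K$ of rational sections, real valued except for $\nu (0)=-\infty$,
such that
\begin{itemize}
\item[{\rm (i)}] $\nu (fs)=\deg f+\nu (s)$ and
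$\nu (s+s')\leq\max (\nu (s),\nu (s'))$ for $f\in\K$ and $s,s'\in E_\K$;
\item[{\rm (ii)}] the infimum of $[s,s']:=\nu (s)+\nu (s')-\deg (s\wedge s')$
over non-zero $s,s'$ is $0$.
\end{itemize}
The pair is {\em stable} if $\nu (s)+cN>0$ for every $N\in\Z$ and every non-zero
algebraic section $s\in H^0(M,E(N))\subset E_\K$.
\label{pair}
\end{definition}

\noindent For a basis $s,s'$ of $E_\K$, Cramer's rule gives
\begin{equation}
0\leq\max (\deg\alpha +\nu (s),\,\deg\beta +\nu (s'))-\nu (\alpha s+\beta s')
\leq [s,s'].
\label{cramer}
\end{equation}
The linear relation among three vectors gives
$[s,s']\geq\min ([y,s],[y,s'])$. Hence $\inf_s[y,s]=0$ for every $y\neq 0$.

On all but finitely many fibers $E$ is isomorphic to $\co (d)\oplus\co (-d)$,
with a fixed $d\geq 0$. Let $v$ be a member of a basis of the free
$\C [u]$-module $H^0(M,E(-d))$. It vanishes identically on no fiber, and it
vanishes nowhere on a fiber of the generic type. So its zero scheme $Z$ has
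finite length $\vert Z\vert$. Conversely a fiber missing $Z$ is of the generic
type, since $H^1(\C P^1,\co (2d))=0$. Let $V_N\subset E_\K$ be the finite
dimensional $\C (u)$-span of $H^0(M,E(N))$, and for $N\geq d$ put
\[\delta_N(\nu ):=\inf_{s\in V_N\setminus 0}[v,s]
=\inf_{s,s'\in V_N\setminus 0}[s,s'].\]
These numbers decrease to $0$. The first infimum is attained, because $\nu (s)$
and $\deg (v\wedge s)$ take only finitely many values modulo $\Z$ on $V_N$:
vectors whose values are distinct modulo $\Z$ are independent over $\C (u)$. The
{\it energy of the pair} is
\begin{equation}
\ce (E,\nu ):=\vert Z\vert +\theta d^2+2d\,\nu (v)+
\sum_{N\geq d}\delta_N(\nu ).
\label{energy}
\end{equation}
Its finiteness does not depend on $v$, and everything below holds for any choice
of $v$.


\section{An inequality over the Riemann sphere}\label{three}

In this section $P=\C P^1$ carries a round form $\sigma$ of area $1$, and
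$\co (1)$ has Chern form $\sigma$. Let $E=\co (d)\oplus\co (-d)$ and let $v$ be
a nowhere zero section of $E(-d)$, spanning a subbundle $L$. Given a metric $h$
on $E$, let $k(h)$ be the $L^2(\sigma )$-norm of the operator norm of
$\Theta /\sigma$. For any line subbundle the form $B=\Theta_{LL}-c_1(L,h)$ is
the square of the second fundamental form, so $B\geq 0$. In particular
$k(h)\geq d$. Put $\varphi =\log\vert v\vert$,
$\overline{\varphi}=\int\varphi\,\sigma$ and
\[S_+(h):=\frac{1}{2\pi}\int_P\vert\nabla\varphi\vert^2+\frac12\int_PB\geq 0,
\qquad S(h):=2d\,\overline{\varphi}+S_+(h).\]
This is Donaldson's functional \cite{don1} written in terms of $L$. That is,
\begin{equation}
\dot{S}=\int_P\tr (\xi\Theta )\qquad\mbox{when }h^{-1}\dot{h}=2\xi .
\label{variation}
\end{equation}
To check this, choose $v'\in H^0(E(d))$ with $v\wedge v'=1$ and write
\[\vert\alpha v+\beta v'\vert^2=\ee^{2\varphi}\vert\alpha -\beta f\vert^2+
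\ee^{-2\varphi}\vert\beta\vert^2\]
with $f$ a smooth section of $\co (2d)$. Then
$c_1(L,h)=d\,\sigma -\ddc\varphi$ and
$B=\frac{\ii}{2\pi}\ee^{4\varphi}\partial\overline{f}\wedge\overline{\partial}f$.
After an integration by parts, varying $\varphi$ and $f$ gives the diagonal and
the off-diagonal part of (\ref{variation}), respectively.

Let $L'\subset E$ be any holomorphic line subbundle, locally spanned by $l$. To
{\it shrink $L'$ by $\ell\geq 0$} is to multiply lengths in $L'$ by
$\ee^{-\ell}$ and in its orthogonal complement by $\ee^\ell$. By
(\ref{variation}) and $B\geq 0$, the new metric $h'$ satisfies
\begin{equation}
\vert s\vert^2_{h'}=\ee^{-2\ell}\vert s\vert^2_h+(\ee^{2\ell}-\ee^{-2\ell})
\frac{\vert s\wedge l\vert^2}{\vert l\vert^2_h},\qquad
S(h')\leq S(h)-2\ell\int_Pc_1(L').
\label{shrink}
\end{equation}
The metric counterpart of $\delta_N(\nu )$ is, for $N\geq d$,
\[\delta_N(h):=\inf\Big\{\int_P\log\frac{\vert v\vert\,\vert s\vert}
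{\vert v\wedge s\vert}\,\sigma\ :\ s\in H^0(P,E(N)),\ v\wedge s\neq 0\Big\}
\geq 0.\]

\begin{lemma}
Let $0<\varepsilon <1$. The following hold with constants $C$ that depend only
on $N$, $d$ and $\varepsilon$.

{\rm (i)} Every non-zero $s\in H^0(P,E(N))$ satisfies
$\sup\log\vert s\vert\leq\int\log\vert s\vert\,\sigma +C(k(h)+1)$.

{\rm (ii)} If $N\geq d$ and $k(h)\leq N+1-\varepsilon$ then $\delta_N(h)\leq C$.

{\rm (iii)} For $N\geq d$ and every $h$,
\[(1-\varepsilon )\sum_{j=d}^N\delta_j(h)\leq S_+(h)+C.\]
\label{sphere}
\end{lemma}

\pf (i) We have
$\ddc\log\vert s\vert\geq -(\vert\Theta /\sigma\vert +\vert N\vert )\sigma$.
Apply Green's formula with a non-negative Green function, which is square
integrable.

(ii) Suppose that $k(h_i)\leq N+1-\varepsilon$ and $\delta_N(h_i)\to +\infty$.
By Uhlenbeck's weak compactness theorem \cite{uhl}, a subsequence of the Chern
connections converges in unitary gauges, weakly in $L^2_1$ and strongly in
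$L^4$. The limit defines a holomorphic bundle
$E_\infty\cong\co (d')\oplus\co (-d')$ \cite[Sect. 14]{ati-bot}, and
$d'\leq\liminf k(h_i)<N+1$. So $E_\infty (N)$ is globally generated and has no
$H^1$.

The operators $\overline{\partial}_i:L^2_1\to L^2$ on $E(N)$ therefore converge
in norm to a surjective operator, and so their kernels converge. Rescale $v$ to
sections $v_i$ of unit $L^2$-norm. A subsequence converges to a non-zero
holomorphic section $v_\infty$. Choose $s_\infty\in H^0(E_\infty (N))$ with
$v_\infty\wedge s_\infty\neq 0$, and holomorphic sections $s_i\to s_\infty$. By
Jensen's inequality $\int\log\vert v_i\vert\,\sigma$ and
$\int\log\vert s_i\vert\,\sigma$ are bounded above. The sections $v_i\wedge s_i$
converge to a non-zero element of $H^0(\co (N-d))$, so
$\int\log\vert v_i\wedge s_i\vert\,\sigma$ is bounded below. Thus
$\delta_N(h_i)$ is bounded along a subsequence, a contradiction.

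(iii) Run Donaldson's heat flow $h_x$ from $h$, given by $\xi =-\Theta /\sigma$.
It exists for all times $x\geq 0$ \cite{don1}, \cite[Ch. VI]{kob}. Write
$k=k(h_x)$. Then $\dot{S}=-2k^2$, and for each fixed section $s$ the derivative
of $\int\log\vert s\vert\,\sigma$ is at most $k$ in absolute value. Hence
\[\dot{S}_+\leq -2k(k-d)\leq 0.\]
For $d\leq j\leq N$ let $x_j$ be the first time at which
$k\leq j+1-\varepsilon$. It is finite because $S_+\geq 0$. By (ii),
\[\delta_j(h)\leq C+2\int_0^{x_j}k\,\dd x.\]
If $x<x_j$ for exactly $n\geq 1$ values of $j$, then the largest of these values
is at least $d+n-1$. So at time $x$ we have
$k-d>n-\varepsilon\geq (1-\varepsilon )n$. Consequently
\[S_+(h)\geq 2\int_0^{+\infty}k(k-d)\,\dd x\geq
2(1-\varepsilon )\sum_{j=d}^N\int_0^{x_j}k\,\dd x,\]
and (iii) follows. \done


\section{The pair of an instanton}\label{four}

Let $(E,h)$ be a rank $2$ Hermitian holomorphic bundle on $M$ or on some $M_T$.
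Let $v$ be a section of $E(-d)$, $d\geq 0$, with discrete zero scheme $Z$.
Applying Sect. \ref{three} on the spheres $(P_u,\sigma_u)$ that miss $Z$ turns
$S$, $S_+$, $\overline{\varphi}$, $k$ and $\delta_N(h)$ into functions of $u$.

\begin{lemma}
For $t\geq 1$ the function $\av{S}_t$ is continuous, and on levels missing $Z$
\[\int_{M_t}c_2(E,h)=\vert Z\cap M_t\vert +\theta d^2+
\frac{\dd}{\dd t}\av{S}_t.\]
\label{chern}
\end{lemma}

\pf Under a variation $h^{-1}\dot{h}=2\xi$ the Bott--Chern formula reads
$\dot{c}_2=\ddc\,\tr (\xi\Theta )$. Shrinking a line subbundle $L$ by $\ell$
leaves the form $c_1(L)$ unchanged and multiplies $B$ by $\ee^{-4\ell}$. As
$\ell\to +\infty$ the form $c_2$ tends to $-c_1(L)^2$. Integration in $\ell$ gives
\[c_2(E,h)=-c_1(L)^2+\tfrac12\ddc B.\]
Blow up points until the ideal of $Z$ becomes that of a divisor $D$. Then $v$
spans a subbundle $L\cong\co (d)\otimes\co (D)$, with
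$c_1(L)=d\,\eta +[D]-\ddc\varphi$. Hence
\[c_1(L)^2=d^2\eta^2+([D]-\ddc\varphi )\wedge (c_1(L)+d\,\eta ).\]
The form $\eta$ vanishes on $D$. Since $Z$ is a local complete intersection, the
part of $D$ over a point of $Z$ has self-intersection equal to minus the length
of $Z$ there. On a fiber missing $Z$, the integral of
$\varphi\,(c_1(L)+d\,\eta )+B/2$ is $S$. So as currents on the $u$-plane
\[\pi_*c_2(E,h)=\pi_*[Z]-d^2\pi_*\eta^2+\ddc S.\]
Integrate over a disk and use (\ref{eta}). \done

We also need a fact in one complex variable.

\begin{lemma}
Let $(\cv ,H)$ be a Hermitian holomorphic bundle over the region $t\geq t_0$ of
the $u$-plane. Suppose that $\log\Vert s\Vert$ is subharmonic for every local
holomorphic section $s$, and that $\det\cv$ has finite total curvature. Then on
$t>t_0$ there are a holomorphic frame $s_i$, real numbers $\mu_i$ and a function
$G\geq 0$ with $\av{G}_t=o(t)$, such that for all $a_i\in\C$
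\[\ee^{-2G}\sum\vert a_i\vert^2\ee^{2\mu_it}\leq
\Big\Vert\sum a_is_i\Big\Vert^2\leq\sum\vert a_i\vert^2\ee^{2\mu_it}.\]
\label{flat}
\end{lemma}

\pf On the annulus $t_0\leq t\leq T$ the Dirichlet problem gives a flat metric
$H_T$ with the boundary values of $H$. The logarithm of the operator norm of the
identity $(\cv ,H_T)\to (\cv ,H)$ is subharmonic, being locally a supremum over
parallel unit sections. So $H\leq H_T$. The function
$\frac12\log\det (H^{-1}H_T)$ is the Green potential on the annulus of the
finite positive measure $\lambda =-c_1(\cv ,H)$. It is at most the Green
potential $G$ of $\lambda$ on $t>t_0$, and
\[\av{G}_t=\int (\min (t,t')-t_0)\,\dd\lambda (t')=o(t).\]
Thus $H\leq H_T\leq\ee^{2G}H$. Locally $H_T=f_T^*f_T$ with $f_T$ holomorphic, so
by Montel's theorem a subsequence converges to a flat metric obeying the same
bounds. Diagonalizing its unitary monodromy gives an orthogonal holomorphic
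frame with lengths $\vert u\vert^{\mu_i}$. \done

For a section $s$ of $E(N)$ let $\Vert s\Vert_u$ be its $L^2(P_u,\omega )$-norm.
We say that $s$ has {\it polynomial growth} if $\Vert s\Vert_u=O(\vert u\vert^C)$
for some $C$.

\begin{theorem}
Let $\nabla_A$ be an instanton, with Hermitian holomorphic bundle $(E,h)$.

{\rm (i)} $E$ has a unique algebraic structure in which the algebraic sections
of every $E(N)$ are the holomorphic sections of polynomial growth.

{\rm (ii)} There is a unique $\nu$ such that $(E,\nu )$ is a pair and
$\log\vert s\vert_h\approx\nu (s)\,t$ for all non-zero $s\in E_\K$.

{\rm (iii)} $\ce (E,\nu )\leq\ce (A)$.

{\rm (iv)} $\nu (s)+cN\geq 0$ for all non-zero $s\in H^0(M,E(N))$, and the pair
is stable if and only if $\nabla_A$ is irreducible.
\label{direct}
\end{theorem}

\pf By (\ref{model}) and the finiteness of the energy,
$\int_1^{+\infty}\av{k^2}_tt^{-2}\dd t<+\infty$. So there is a sequence of
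{\it good levels} $t\to +\infty$ on which $\av{k}_t=o(t)$.

{\it Step 1: finitely many fibers jump.} Off a discrete set of fibers $E$ has a
constant type $\co (d)\oplus\co (-d)$. The sheaf $\pi_*E(-d)$ is coherent and
torsion free, hence free. A member $v$ of a basis has a discrete zero scheme
$Z$. By (\ref{sub}), $\av{\varphi}_t\geq -Ct$. By the Poincar\'e inequality,
$\vert\overline{\varphi}-\int_{P_u}\varphi\,\omega\vert\leq C\sqrt{S_+}$. Hence
\[\av{S}_t\geq\tfrac12\av{S_+}_t-Ct.\]
On the other hand Lemma \ref{chern} gives
$\frac{\dd}{\dd t}\av{S}_t\leq\ce (A)-\vert Z\cap M_t\vert$. It follows that $Z$
is finite, and that
\begin{equation}
\av{S_+}_t\leq Ct,\qquad d\av{\overline{\varphi}}_t\leq Ct.
\label{linear}
\end{equation}

{\it Step 2: direct images.} Let $N=-d$ or $N\geq d$. For large $t$ consider the
bundle $\cv_N=\pi_*E(N)$ with the metric $t^{-C}\Vert\cdot\Vert_u$, where $C$ is
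as in (\ref{sub}). For a local section $s$ and any holomorphic function $f(u)$,
the function $t^{-2C}\vert\ee^fs\vert^2$ is subharmonic. So is its fiber
integral $t^{-2C}\vert\ee^f\vert^2\Vert s\Vert_u^2$. As $f$ is arbitrary,
$\log (t^{-C}\Vert s\Vert_u)$ is subharmonic.

We check that $\det\cv_N$ has finite total curvature. For $N\geq d$ the exact
sequence
\[0\to H^0(\co (N+d))\stackrel{v}{\longrightarrow}\cv_N
\stackrel{v\wedge}{\longrightarrow}H^0(\co (N-d))\to 0\]
and the monomial bases define a holomorphic frame $\varpi$ of $\det\cv_N$. On a
given fiber choose $v'\in H^0(E(d))$ with $v\wedge v'=1$ and
$\int\log\vert v'\vert\,\sigma_u\leq\delta_d(h)+1-\overline{\varphi}$. Then
$\varpi$ is the exterior product of the $N+d+1$ sections $z^jv$ and the $N-d+1$
sections $z^jv'$. Parts (i) and (iii) of Lemma \ref{sphere} give
\[\log\Vert\varpi\Vert_u\leq 2d\,\overline{\varphi}+C(S_++k+t).\]
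For $N=-d<0$ take $\varpi =v$, for which
$\log\Vert\varpi\Vert_u\leq\overline{\varphi}+C(k+1)$. In both cases
(\ref{linear}) shows that the mean of $\log\Vert\varpi\Vert$ is at most $Ct$ on
good levels. For the twisted metric this mean is convex, so its derivative is
bounded. This says that the total curvature is finite.

Lemma \ref{flat} now gives a frame $s_i$ of $\cv_N$ such that for large $t$
\begin{equation}
-G-C\leq\log\Big\Vert\sum a_is_i\Big\Vert_u-\max_i(\log\vert a_i\vert +\mu_it)
\leq C\log t,\qquad\av{G}_t=o(t).
\label{frame}
\end{equation}

{\it Step 3: the algebraic structure.} Take a member $v_1$ of this frame of
$\cv_{-d}$, and a member $s_i$ of the frame of $\cv_d$ with
$v_1\wedge s_i\not\equiv 0$. This product is a function of $u$ of polynomial
growth, so it is meromorphic at infinity. For large $t$ the sections $v_1$ and
$v_2=s_i/(v_1\wedge s_i)$ have polynomial growth and identify $E$ with
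$\co (d)\oplus\co (-d)$. Use them to extend $E$ to $\C P^1\times\C P^1$, where
it is algebraic by GAGA. The components of a section $s$ are $s\wedge v_2$ and
$v_1\wedge s$. So $s$ has polynomial growth exactly when it is meromorphic along
$u=\infty$. This proves (i); uniqueness holds because $E(N)$ is globally
generated for large $N$.

The frames in (\ref{frame}) are meromorphic at $u=\infty$. Expand them in a
basis of $V_N$ and truncate the Laurent series of the coefficients at a high
order. This preserves (\ref{frame}), so we may assume that the $s_i$ form a
basis of $V_N$.

{\it Step 4: growth exponents.} Let $0\neq s=\sum a_i(u)s_i\in V_N$ and
$\lambda =\max (\deg a_i+\mu_i)$. By (\ref{frame}) and Jensen's inequality, the
positive part of $\log\vert s\vert -\lambda t$ has integral $O(\log t)$ on each
fiber. By (\ref{frame}) and Lemma \ref{sphere}(i), its negative part has
integral at most $C(G+k+\log t)$. So $\av{\log\vert s\vert}_t/t\to\lambda$ along
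good levels, and then along all levels by convexity and (\ref{sub}). Together
with the bound on the positive part this gives
$\log\vert s\vert\approx\lambda t$. It makes no difference whether $s$ is
measured in $E(N)$ or in $E$.

Every rational section is a multiple of such an $s$ by an element of $\K$. So by
(\ref{degree}) there is a function $\nu$ with $\log\vert s\vert\approx\nu (s)t$
for all non-zero $s\in E_\K$. It satisfies part (i) of Definition \ref{pair}.
Also $[s,s']\geq 0$, because $\vert s\wedge s'\vert\leq\vert s\vert\vert s'\vert$.

{\it Step 5: the energy.} From now on let $v$ be algebraic, chosen as in Sect.
\ref{two}. We have $\deg (v\wedge s_i)\leq\nu (v)+\mu_i-\delta_N(\nu )$. So for
any $s=\sum a_is_i$ on a single fiber
\[\sup_{P_u}\log\vert v\wedge s\vert\leq\max_i(\log\vert a_i\vert +\mu_it)+
(\nu (v)-\delta_N(\nu ))t+C.\]
Bounding $\int\log\vert s\vert\,\sigma_u$ from below by (\ref{frame}) and Lemma
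\ref{sphere}(i), we obtain
\begin{equation}
\delta_N(h)\geq\delta_N(\nu )\,t+(\overline{\varphi}-\nu (v)t)-G-C(k+1).
\label{compare}
\end{equation}
Insert this into Lemma \ref{sphere}(iii), average over good levels and divide by
$t$. With Lemma \ref{chern} we get
\[\ce (A)-\vert Z\vert -\theta d^2=\lim_{t\to +\infty}\frac{\av{S}_t}{t}
\geq 2d\,\nu (v)+(1-\varepsilon )\sum_{j=d}^N\delta_j(\nu ).\]
Letting $\varepsilon\to 0$ and $N\to +\infty$ proves (iii). It also shows that
$\delta_N(\nu )\to 0$. So part (ii) of Definition \ref{pair} holds, and (ii) is
proved.

{\it Step 6: stability.} Write a non-zero $s\in H^0(M,E(N))$ as $fl$, where
$l\in H^0(M,E(N'))$ has isolated zeros, $N'\leq N$ and $f$ is a polynomial. Then
$\nu (s)+cN\geq\nu (l)+cN'$. Let $B$ belong to the line subbundle spanned by $l$
away from its zeros. The HYM equation gives
$\ddc\log\vert l\vert\wedge\omega =(B-N'\eta )\wedge\omega$. There is no mass at
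the zeros, since a closed positive $(1,1)$-current on a surface does not charge
points. By (\ref{jensen}) and (\ref{eta}),
\begin{equation}
\nu (l)+cN'=\int_MB\wedge\omega\geq 0,
\label{slope}
\end{equation}
with equality exactly when the subbundle is parallel. Finally, every parallel
line subbundle is algebraic, because the orthogonal projection onto it is
holomorphic and preserves polynomial growth. This proves (iv). \done


\section{The classification and the energy identity}\label{five}

For two metrics on $E$ let $\rho (h,h')\geq 0$ be the logarithm of the
Hilbert--Schmidt norm of the identity $(E,h)\to (E,h')$. It is symmetric in $h$
and $h'$, because the rank is $2$ and the determinants agree.

\begin{lemma}
Instantons with isomorphic pairs are gauge equivalent.
\label{unique}
\end{lemma}

\pf We have two HYM metrics $h,h'$ on $E$ with the same $\nu$. The function
$\rho =\rho (h,h')$ is subharmonic. For any basis $s,s'$ of $E_\K$
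\[\ee^\rho\leq\sqrt{2}\;\frac{\vert s\vert_h\vert s'\vert_{h'}+
\vert s\vert_{h'}\vert s'\vert_h}{\vert s\wedge s'\vert},\]
so $\av{\rho}_t\leq [s,s']t+o(t)$. Hence $\av{\rho}_t=o(t)$, and by
(\ref{jensen}) $\rho$ is harmonic. Then $\ee^{-\rho}$ is bounded and
subharmonic, so it too is harmonic by (\ref{jensen}). Thus $\rho$ is constant.
By Bochner's formula the identity $(E,h)\to (E,h')$ is parallel, and its unitary
part is a gauge equivalence. \done

The next lemma will give both the existence of instantons and their continuous
dependence on $\nu$. In it $h_0$ is a metric on $E$ of bounded curvature for
which algebraic sections have polynomial growth.

\begin{lemma}
Let $(E,\nu )$ be stable and let $h_n$ be HYM metrics on $E$ over $M_{T_n}$,
where $T_n\to +\infty$. Put $\rho_n=\rho (h_0,h_n)$ and assume that
\begin{itemize}
\item[{\rm (a)}] $\limsup_n\int_{M_t}c_2(E,h_n)$ is bounded independently of $t$;
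\item[{\rm (b)}] $\rho_n\leq C_1T_n$ on $\partial M_{T_n}$;
\item[{\rm (c)}] there is a collection of algebraic sections of the bundles
$E(N)$ on which $\inf [s,s']=0$, and each member $s$ of it is a locally uniform
limit of holomorphic sections $s_n$ with
$\av{(\log\vert s_n\vert_{h_n}-\nu (s)T_n)_+}_{T_n}=o(T_n)$.
\end{itemize}
Then along a subsequence the $\rho_n$ are locally uniformly bounded, and the
Chern connections converge in Uhlenbeck's sense to an instanton $(E,h)$ with
pair $(E,\nu )$. Moreover $\rho (h_0,h)\leq C_2t+O(1)$ on $t\geq 1$, where $C_2$
depends only on $C_1$ and $h_0$.
\label{limit}
\end{lemma}

\pf By (\ref{sub}), $\rho_n+C\psi$ is subharmonic. Since $t$ is harmonic, the
maximum of $\rho_n+C\psi$ over $M_t$ is a convex function of $t$. Let
$m_n\geq 0$ be its value at $t=1$. By (b),
\begin{equation}
\rho_n\leq m_n+C_2\max (t,1).
\label{three-circles}
\end{equation}
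So the holomorphic maps $\Phi_n=\ee^{-m_n}{\rm Id}:(E,h_0)\to (E,h_n)$ are
locally uniformly bounded. By the mean value inequality their $L^2$-norms on
$M_2$ are bounded below.

By (a) a subsequence of the connections converges to an instanton $(E',h')$,
whose pair we call $(E',\nu')$. After passing to a further subsequence, the
$\Phi_n$ converge away from the bubbling points to a holomorphic map
$\Phi :E\to E'$. It extends over these points and is non-zero by bounded
convergence. By (\ref{three-circles}) it preserves polynomial growth, so it is
algebraic.

For $s$ as in (c), the functions $(\log\vert\Phi_ns_n\vert -\nu (s)t-C\log t)_+$
are subharmonic on $1\leq t\leq T_n$. Their means are bounded at $t=1$ and are
$o(T_n)$ at $t=T_n$. By convexity the mean of the limit function is bounded
independently of $t$. So $\nu'(\Phi s)\leq\nu (s)$. By (\ref{cramer}) and (c)
this inequality extends to all $s\in E_\K$.

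The determinant of $\Phi$ is the constant $\lim\ee^{-2m_n}$. Suppose that it is
zero. Then the kernel of $\Phi$ is generated by some $l\in H^0(M,E(N))$ with
isolated zeros, and $\Phi s=(l\wedge s)\,l'$ with $0\neq l'\in H^0(M,E'(-N))$.
For every $s$ independent of $l$ we find
\[\nu'(l')\leq\nu (s)-\deg (l\wedge s)=[l,s]-\nu (l).\]
Taking the infimum and using stability gives $\nu'(l')\leq -\nu (l)<cN$. This
contradicts Theorem \ref{direct}(iv).

So $m_n$ is bounded, and a constant multiple of $\Phi$ is an isomorphism. We use
it to identify $E'$ with $E$. Then $\nu'\leq\nu$, and also
$\nu'(s)\geq\deg (s\wedge s')-\nu (s')=\nu (s)-[s,s']$ for every $s'$. Hence
$\nu'=\nu$. The remaining claims follow from (\ref{three-circles}). \done

\begin{theorem}
Let $(M,g)$ be a Riemannian Kerr space. The map $\nabla_A\mapsto (E,\nu )$ of
Theorem \ref{direct} is a bijection from the gauge equivalence classes of
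irreducible finite energy ${\rm SU}(2)$ instantons onto the isomorphism classes
of stable pairs with $\ce (E,\nu )<+\infty$. The energy is
\[\frac{1}{8\pi^2}\Vert F_A\Vert^2_{L^2(M)}=\vert Z\vert +\theta d^2+
2d\,\nu (v)+\sum_{N\geq d}\delta_N(\nu ).\]
The reducible instantons form one gauge equivalence class for each integer
$d\geq 0$, of energy $(1+\sqrt{1-\theta^2})\,d^2$.
\label{classification}
\end{theorem}

\pf Let $(E,\nu )$ be stable and of finite energy. We construct an instanton
with this pair and with energy at most $\ce (E,\nu )$. By Theorem \ref{direct}
and Lemma \ref{unique} this proves all the claims about irreducible instantons.

Write $\lambda =\nu (v)$, $\delta_N=\delta_N(\nu )$ and
$\lambda_N=\lambda -\delta_N/2$. For $N\geq d$ take an element of $V_N$
minimizing $[v,\cdot\,]$, and multiply it by an element of $\K$ to get $l_N$ with
\[v\wedge l_N=1,\qquad\nu (l_N)=\delta_N-\lambda .\]
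For large $t$, the section $l_N$ spans on each fiber a subbundle of degree at
least $-N$. Note that $l_d\in V_d$. Define
\begin{equation}
\nu_N(\alpha v+\beta l_N):=\max (\deg\alpha +\lambda_N,\ \deg\beta -\lambda_N).
\label{approximant}
\end{equation}
By (\ref{cramer}), $\vert\nu_N-\nu\vert\leq\delta_N/2$. We have
$l_{N+1}-l_N=fv$ with $\deg f\leq\delta_N-2\lambda =-2\lambda_N$. So
(\ref{approximant}) remains true when $l_N$ is replaced by $l_{N+1}$.

Let $h_0$ be a metric on $E$ for which the sections $v$ of $E(-d)$ and $l_d$ of
$E(d)$ are orthonormal for large $t$. For large $T$ we define metrics $h^N_T$
over $\partial M_T$ by induction on $N$. In $h^d_T$ the sections $v$ and $l_d$
are orthogonal, with lengths $\ee^{\lambda_dT}$ and $\ee^{-\lambda_dT}$. To get
$h^{N+1}_T$ from $h^N_T$, shrink the subbundle spanned by $l_{N+1}$ by
\[\ell =(\lambda_{N+1}-\lambda_N)T=(\delta_N-\delta_{N+1})T/2.\]
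The first formula in (\ref{shrink}), together with (\ref{degree}) and
(\ref{approximant}), shows inductively that for each fixed $n$ and $s\neq 0$
\begin{equation}
\log\vert s\vert_{h^n_T}\approx\nu_n(s)\,T.
\label{boundary}
\end{equation}
The second formula in (\ref{shrink}) gives, on every fiber of $\partial M_T$,
\begin{equation}
\frac{S(h^n_T)}{T}\leq 2d\lambda_d+\sum_{N=d}^{n-1}(N+1)(\delta_N-\delta_{N+1})
=2d\lambda +\sum_{N=d}^{n-1}\delta_N-n\delta_n\leq\Lambda ,
\label{action}
\end{equation}
where $\Lambda :=2d\lambda +\sum_{N\geq d}\delta_N$. Adding up the amounts of
shrinking gives $\rho (h_0,h^n_T)\leq (\vert\lambda_d\vert +\delta_d/2)T+1$.

Choose $T_n\to +\infty$ so fast that at $T=T_n$ the mean error in
(\ref{boundary}) is at most $T_n/n$ for $s=v,l_d,\dots ,l_n$. Let $h_n$ solve
the Dirichlet problem on $M_{T_n}$ with boundary value $h^n_{T_n}$. Condition
(b) of Lemma \ref{limit} holds with $C_1=\vert\lambda_d\vert +\delta_d/2+1$.
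Condition (c) holds, with $s_n=s$, for $v$ and the $l_N$ with their denominators
cleared.

To check (a), fix a large $t$. Since $c_2(E,h_n)\geq 0$, Lemma \ref{chern} shows
that $\av{S(h_n)}$ is convex on $[t,T_n]$. On $\partial M_t$ we have
$S(h_n)\geq 2d\,\overline{\varphi}\geq -2d\max_{M_t}\rho_n$. With (\ref{action})
this gives
\begin{equation}
\int_{M_t}c_2(E,h_n)\leq\vert Z\vert +\theta d^2+
\frac{\Lambda T_n+2d\max_{M_t}\rho_n}{T_n-t}.
\label{upper}
\end{equation}
By the maximum principle for $\rho_n+C\psi$ we have $\rho_n\leq CT_n$
everywhere, so (a) holds. Lemma \ref{limit} yields an instanton with pair
$(E,\nu )$. It also shows that $\max_{M_t}\rho_n$ stays bounded along the
subsequence. Hence by (\ref{upper}) and Fatou's lemma the energy is at most
$\vert Z\vert +\theta d^2+\Lambda =\ce (E,\nu )$, as required.

If $\nabla_A$ is reducible then $E=\co (d)\oplus\co (-d)$ with parallel
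summands. By (\ref{slope}), $\nu$ takes the values $cd$ and $-cd$ on their
generators. By (\ref{cramer}) this determines $\nu$, so there is at most one
class for each $d$. For existence, let $\omega^-$ be the pullback of $\omega$
under $\vartheta\mapsto\pi -\vartheta$. It is closed and anti-self-dual, with
period $\pm 1$ on $S^2$. So $d\,\omega^-$ is the Chern form of a connection on a
line bundle $L$. Then $L\oplus L^{-1}$ is an instanton of energy
$d^2\int_M\omega^2$, which is computed in Lemma \ref{kerr}. \done

\begin{remark}\rm 1. The integrality statement of \cite{ete} is visible in the
energy identity. Assume the rapid decay condition
$R\,\Vert F_A\Vert^2_{L^2(r>R)}\to 0$ of \cite{ete-jar, ete}. Then
$\av{k^2}_t\to 0$ along a sequence of levels. On these levels there are fibers
with $k\leq\frac12$ on which the error terms of (\ref{compare}) are $o(t)$. So
$d=0$, and $\delta_0(\nu )=0$ by Lemma \ref{sphere}(ii). The energy is then the
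integer $\vert Z\vert$. No holonomy condition is needed.

2. If $\vert F_A\vert_g=O(r^{-2})$ then $k$ is bounded. The same argument gives
$\delta_N(\nu )=0$ for large $N$, so the series is a finite sum.
\end{remark}


\section{The energy spectrum and the size of the moduli spaces}\label{six}

By Theorem \ref{classification} the remaining questions are algebraic. We begin
by constructing pairs from continued fractions.

Let $E$ be trivial, with a frame $y_{-1},y_0$ such that $y_{-1}\wedge y_0=1$.
For $n\geq 1$ take monomials
\[p_n=\gamma_nu^{i_n}z^{j_n},\qquad\gamma_n\in\C^*,\quad i_n\in\Z ,\quad
j_n\geq 1,\]
and put
\[\varepsilon_n=i_n+\theta j_n,\qquad N_n=j_1+\dots +j_n,\qquad
\ell_n=\frac{\varepsilon_n+\varepsilon_{n+1}}{2},\qquad
y_n=p_ny_{n-1}+y_{n-2},\]
with $N_0=0$. Then $y_n\in V_{N_n}$ and $y_{n-1}\wedge y_n=\pm 1$. Assume that
all $\ell_n$ are positive and that $\ell :=\sum\ell_n$ is finite. For $n\geq 0$
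define
\[\nu_n(\alpha y_n+\beta y_{n-1}):=\max\Big(\deg\alpha -
\frac{\varepsilon_{n+1}}{2},\ \deg\beta +\frac{\varepsilon_{n+1}}{2}\Big).\]
We also allow the sequence to stop at some $p_n$. In that case
$\varepsilon_{n+1}$ is any real number with $\ell_n>0$, and the limit below
means $\nu_n$.

\begin{lemma}
The limit $\nu =\lim\nu_n$ exists, $(E,\nu )$ is a pair, and
\begin{equation}
\nu =\nu_{n-1}+\sum_{i\geq n}\ell_i\qquad\mbox{on $V_N$ whenever $N<N_n$.}
\label{best}
\end{equation}
The energy of the pair is $2\sum N_n\ell_n$. The pair is stable if
$\vert\varepsilon_1\vert /2<\ell <c-\vert\varepsilon_1\vert /2$.
\label{fraction}
\end{lemma}

\pf For $s=\alpha y_n+\beta y_{n-1}=(\alpha p_n+\beta )y_{n-1}+\alpha y_{n-2}$
we have
\[\nu_{n-1}(s)=\max (\deg\alpha +\varepsilon_n/2,\ \deg\beta -\varepsilon_n/2).\]
So $\vert\nu_n-\nu_{n-1}\vert\leq\ell_n$. Thus the $\nu_n$ converge uniformly,
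and the limit satisfies Definition \ref{pair}.

Call $s$ {\it $n$-close} if $\deg\beta <\deg\alpha +\varepsilon_n$. If $s$ is
not $n$-close then $\nu_n(s)=\nu_{n-1}(s)+\ell_n$. Now let $s\in H^0(M,E(N))$ be
$n$-close; here $\alpha ,\beta\in\C [u^{\pm 1},z]$. The part of highest degree
of $\alpha p_n+\beta$ is that of $\alpha$ multiplied by $p_n$. If $n\geq 2$ then
$s$ is also $(n-1)$-close, because $\varepsilon_{n-1}+\varepsilon_n>0$. By
induction, the part of highest degree of the $y_0$-component of $s$ is non-zero
and divisible by $z^{N_n}$. Hence $N\geq N_n$. This proves (\ref{best}).

For $N_{n-1}\leq N<N_n$ the space $V_N$ contains $y_{n-1}$ and $y_{n-2}$, so
(\ref{best}) gives $\delta_N(\nu )=2\sum_{i\geq n}\ell_i$. If the sequence stops
at $p_n$ then $\delta_N(\nu )=0$ for $N\geq N_n$. Since $d=0$ and $Z$ is empty,
summation gives the energy.

Finally, a non-zero $s\in H^0(M,E(N))$ has $N\geq 0$ and
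$\nu_0(s)\geq -\vert\varepsilon_1\vert /2$. If $N=0$ then
$\nu (s)=\nu_0(s)+\ell >0$. If $N\geq 1$ then
$\nu (s)\geq\nu_0(s)-\ell >-c\geq -cN$. \done

\begin{theorem}
Let $(M,g)$ be the Riemannian Kerr space with parameters $m,a$, let
$\theta =a/\sqrt{m^2+a^2}$, and let $\mu (\theta )$ be as in {\rm (\ref{mu})}.
Then the set of energies of finite energy ${\rm SU}(2)$ instantons over $(M,g)$ is
\[\{ 0\}\cup (\mu (\theta ),+\infty ),\]
and each positive value is the energy of an irreducible instanton. In particular
$0$ is isolated in the spectrum if and only if $\theta$ is a badly approximable
irrational number.
\label{spectrum}
\end{theorem}

\pf We first show that a non-flat instanton has energy $\ce >\mu (\theta )$. For
rational $\theta$ we have $\mu (\theta )=0$, so let $\theta$ be irrational.
Since $\mu (\theta )\leq\frac12$ we may assume that $\ce <1$. Then the instanton
is irreducible and its pair is stable. If $d\geq 1$, stability gives
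$\nu (v)>cd$ and so $\ce >(\theta +2c)d^2>1$. Hence $d=0$, and $Z$ is empty. So
$E$ is an extension of $\co$ by $\co$, which is trivial because $H^1(M,\co )=0$.

The values of $\nu$ on non-zero elements of $H^0(M,E)=\C [u]^2$ are positive and
form a discrete set. Choose a basis $v,v'$ of this module with $v\wedge v'=1$
and with $\lambda +\lambda'$ minimal, where $\lambda =\nu (v)$ and
$\lambda'=\nu (v')$. Say that there is {\it cancellation at level $N$} if
\[\nu (\alpha v+\beta v')<\max (\deg\alpha +\lambda ,\,\deg\beta +\lambda')\]
for some polynomials $\alpha ,\beta$ of degree at most $N$ in $z$. If there is
none then $\delta_N(\nu )=\lambda +\lambda'>0$. Since $\delta_N(\nu )\to 0$,
there is a least level $q$ with cancellation, and $\ce\geq q(\lambda +\lambda')$.

In a cancellation the two terms of the maximum are equal. The inequality
persists when $\alpha$ and $\beta$ are replaced by their monomials of highest
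degree, which are unique as $\theta$ is irrational. Let $\gamma u^iz^j$ be the
ratio of the second monomial to the first. Then
\[\lambda -\lambda'=i+\theta j,\qquad\vert j\vert\leq q,\qquad
\nu (v+\gamma u^iz^jv')<\lambda .\]
If $j=0$ we could lower $\lambda +\lambda'$, by replacing $v$ with
$v+\gamma u^iv'$ when $i\geq 0$, or $v'$ with $v'+\gamma^{-1}u^{-i}v$ when
$i<0$. So $j\neq 0$. As $\lambda$ and $\lambda'$ are positive,
\[\ce\geq\vert j\vert (\lambda +\lambda')>\vert j\vert\,\vert\lambda -\lambda'
\vert\geq\vert j\vert\,{\rm dist}(j\theta ,\Z )\geq\mu (\theta ).\]

Conversely let $\ce >\mu (\theta )$. By Theorem \ref{classification} it suffices
to find a stable pair of energy $\ce$, and we use Lemma \ref{fraction}. If
$\theta$ is rational, take a single monomial with $\varepsilon_1=0$ and
$j_1>\ce /2c$, and put $\ell_1=\ce /2j_1$.

If $\theta$ is irrational, choose $i_1,j_1$ with
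$j_1\vert\varepsilon_1\vert <\ce$ and
$j_1\vert\varepsilon_1\vert\leq{\rm dist}(\theta ,\Z )$. Then
$\vert\varepsilon_1\vert\leq 1-\theta <c$. Fix $x$ with
$0<x<c-\vert\varepsilon_1\vert$. For each $J$ the numbers $i+\theta j$ with
$j\geq J$ are dense in $\R$. So we can choose $(i_n,j_n)$ for $n=2,3,\dots$ in
turn, with $j_n>2^n\ce /x$, in such a way that
\begin{equation}
\vert\varepsilon_1\vert <2\ell_1<\min (\ce /j_1,\ 2c-\vert\varepsilon_1\vert -2x)
\label{first}
\end{equation}
and, for $n\geq 2$,
\[\frac{R_n}{2}<2N_n\ell_n<R_n,\qquad\mbox{where }
R_n:=\ce -2\sum_{i<n}N_i\ell_i>0.\]
Then $2\sum N_n\ell_n=\ce$ and $\sum_{n\geq 2}\ell_n<x$. So the pair is stable
and has energy $\ce$, whatever the coefficients $\gamma_n$ are. \done

Let $\cm (\ce )$ be the space of gauge equivalence classes of irreducible
instantons of energy $\ce$. It carries the usual Hausdorff topology of smooth
convergence on compact sets modulo gauge.

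\begin{theorem}
If $\theta$ is irrational and $\ce >\mu (\theta )$, then $\cm (\ce )$ contains a
subspace homeomorphic to the infinite product $S^1\times S^1\times\cdots$. In
particular $\cm (\ce )$ is not a countable union of subspaces that are finite
dimensional manifolds.
\label{cube}
\end{theorem}

\pf Keep the exponents chosen at the end of the last proof. Put $\gamma_1=1$ and
let $\gamma =(\gamma_2,\gamma_3,\dots )$ range over the product of unit circles.
We get stable pairs $(E,\nu^\gamma )$ of energy $\ce$, hence a map from this
compact product to $\cm (\ce )$. We show that it is injective and continuous.

An isomorphism from $(E,\nu^\gamma )$ to $(E,\nu^{\gamma'})$ is a matrix
$U\in{\rm SL}(2,\C [u])$, so it preserves $V_{N_1}$. By (\ref{best}), on this
space both functions equal $\nu_1+\sum_{i\geq 2}\ell_i$, which does not involve
$\gamma$. Hence $\nu_1(Uy_1)=\nu_1(y_1)=-\varepsilon_2/2$, and by (\ref{first})
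\[\deg (y_1\wedge Uy_1)\leq -\varepsilon_2=\varepsilon_1-2\ell_1<
\min (0,2\varepsilon_1).\]
But $y_1\wedge Uy_1=f_0+f_1p_1+f_2p_1^2$, where $f_0,f_1,f_2\in\C [u]$ are, up
to sign, the off-diagonal entries of $U$ and the difference of its diagonal
entries. The three terms involve different powers of $z$, and a non-zero term
has degree at least $\min (0,2\varepsilon_1)$. So they all vanish and $U=\pm 1$.
Thus $\nu^\gamma =\nu^{\gamma'}$. If $n$ were the first index with
$\gamma_n\neq\gamma'_n$, then $y'_n=y_n+(p'_n-p_n)y_{n-1}$, and (\ref{best})
would give $\nu^\gamma (y'_n)-\nu^{\gamma'}(y'_n)=2\ell_n>0$. So
$\gamma =\gamma'$.

Now let $\gamma^{(i)}\to\gamma$. In the proof of Theorem \ref{classification} we
may take $v=y_{-1}$, $l_d=y_0$ and the constant metric $h_0$ for all these pairs.
The constant $C_1$ used there does not depend on the coefficients. By Lemma
\ref{limit} the HYM metrics $h_i$ belonging to $\gamma^{(i)}$ therefore satisfy
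$\rho (h_0,h_i)\leq C_2t+C(i)$, with $C_2$ independent of $i$.

We apply Lemma \ref{limit} again, this time to $\nu^\gamma$ and the restrictions
of $h_i$ to $M_{T_i}$. Condition (a) is clear, and (b) holds if $T_i$ grows fast
enough. For (c) use the sections $y_n$, multiplied by powers of $u$ that clear
their poles. We have $y_n^{(i)}\to y_n$, and by (\ref{best}) the number
$\nu^{\gamma^{(i)}}(y^{(i)}_n)$ equals $\nu^\gamma (y_n)$. So (c) follows from
Theorem \ref{direct}(ii), again if $T_i$ grows fast enough. Hence every
subsequence has a further subsequence converging in Uhlenbeck's sense to the
instanton of $\gamma$. All the energies equal $\ce$, so there is no bubbling.
This proves continuity.

The product of circles contains a Hilbert cube, and the Hilbert cube is not a
countable union of finite dimensional subspaces \cite[Ch. IV]{hur-wal}. \done

\begin{remark}\rm 1. The badly approximable numbers have measure zero but
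include all quadratic irrationals. So the Kerr spaces with an energy gap and
those without one are both dense in the family. As an example take $a=m$, so
that $\theta =1/\sqrt{2}$. For $0\leq p\leq q$ we have
\[q\vert q\theta -p\vert =\frac{\vert q^2-2p^2\vert}{2(\theta +p/q)}
\geq\frac{1}{2(1+\theta )}=1-\theta ,\]
with equality at $p=q=1$. The spectrum is therefore
$\{ 0\}\cup (1-1/\sqrt{2},+\infty )$.

2. The instantons of Theorem \ref{cube} have $\delta_N(\nu )>0$ for all $N$. By
the Remark of Sect. \ref{five}, none of them has quadratically decaying
curvature. So the decay theorem of \cite{che-ste} does not extend to Kerr spaces
with irrational $\theta$.

3. For $\theta =0$ we have $c=1$. Lemma \ref{fraction} with the single monomial
$p_1=z$ then gives one stable pair of each energy $2\ell_1\in (0,2)$. This is
the range of energies found in \cite{nag-oli} for irreducible spherically
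symmetric instantons.
\end{remark}


\section{Conclusion and outlook}\label{seven}

For ${\rm SU}(2)$ instantons over the Kerr space, finite energy is enough for a
complete algebraic description. The answer depends on the arithmetic of the
rotation angle. The bottom of the positive energy spectrum is the Diophantine
constant $\mu (\theta )$, and for every irrational angle the non-empty moduli
spaces of positive energy are infinite dimensional.

In \cite{ete} it was suggested that Yang--Mills theory over an ALF space is
related to a two dimensional conformal field theory on the surface at infinity.
A classical form of such a relation appears in our proof. For $d=0$ the
functional $S$ is the Wess--Zumino--Witten action with target
${\rm SL}(2,\C )/{\rm SU}(2)$ \cite{gaw}. By Lemma \ref{chern} the energy of an
instanton with $d=0$ is the number of its jumping spheres, counted with
multiplicity, plus the growth rate of this action on distant spheres. We make no
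claim about the quantum theory.

The classification of the irreducible instantons used only that $\omega$ is a
K\"ahler form on $\C\times\C P^1$, with fibers of area $1$, which is uniformly
equivalent to (\ref{model}). It therefore holds for every such form, with $c$
the area of the curve $z=\infty$. We have not treated larger gauge groups, or
other gravitational instantons with a screw motion at infinity such as the
Chen--Teo spaces. It would be interesting to know whether bad approximability
decides the existence of an energy gap there as well.

\end{document}
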